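\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}

\begin{document}
\title{Directed Shortest Paths in $O(m+n\log^{6/7}n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm for exact single-source shortest paths in directed graphs with $n$ vertices, $m$ edges, and nonnegative real weights. It runs in $O(m+n\log^{6/7}n)$ expected time in the comparison-addition model. This improves the $O(m+n\log n)$ bound of Fredman and Tarjan~\cite{ft87} whenever $m=o(n\log n)$. The time is linear, and hence optimal, whenever $m=\Omega(n\log^{6/7}n)$. Linear time was previously known only for $m=\Omega(n\log n)$.
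\end{abstract}

\section{Introduction}

The single-source shortest path (SSSP) problem is to compute the distances from a source $s$ to all $n$ vertices of a graph with $m$ weighted edges. As in Hu and Song~\cite{hs26}, our graphs are directed, the weights are nonnegative reals, and an algorithm may only add and compare them.

The following bounds are known when $s$ reaches every vertex.
\begin{itemize}
\item Fibonacci heaps~\cite{ft87} implement Dijkstra's algorithm~\cite{dijkstra59} in $O(m+n\log n)$ time. The term $n\log n$ is the cost of sorting the vertices by distance. If that order is part of the output, a suitable implementation is universally optimal~\cite{hhrrt24}.

\item For integer weights on the word RAM, Thorup obtained linear time on undirected graphs~\cite{thorup99} and $O(m+n\log\log n)$ time on directed graphs~\cite{thorup04}.

\item For undirected graphs with real weights, the bound of Pettie and Ramachandran~\cite{pr05} depends on the ratio of the weights. Duan, Mao, Shu, and Yin~\cite{dmsy23} broke the sorting barrier for arbitrary weights, with later refinements in~\cite{yan26,kr26}. Gholami and Hajiaghayi~\cite{gh26} reached $O(m+n\log\log\log n)$ expected time.

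\item For directed graphs with real weights, Duan, Mao, Mao, Shu, and Yin~\cite{dmmsy25} obtained $O(m\log^{2/3}n)$ time. Duan, Mao, Shu, and Yin~\cite{dmsy26} obtained $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$. For $m=O(n)$, Hu and Song~\cite{hs26} and Grishin and Zabokritskiy~\cite{gz26} lowered this to $O(n\sqrt{\log n}(\log\log n)^{1/4})$.
\end{itemize}

Every bound in the last item multiplies $m$ by at least $\sqrt{\log n}$. None of them is linear at any density, and none improves on Fibonacci heaps once $m\ge n\sqrt{\log n}$.

\begin{table}[htbp]
\centering\footnotesize
\caption{Bounds for exact SSSP with nonnegative real weights in the comparison-addition model, up to constant factors. The Graph column distinguishes directed (D) from undirected (U) inputs. The R/D column distinguishes randomized from deterministic algorithms.}
\begin{tabular}{llllll}
\toprule
Year & Authors & References & Graph & R/D & Running time\\
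\midrule
1959 & Dijkstra & \cite{dijkstra59} & D/U & D & $n^2+m$\\
1987 & Fredman-Tarjan & \cite{ft87} & D/U & D & $m+n\log n$\\
2023 & Duan-Mao-Shu-Yin & \cite{dmsy23} & U & R & $m\sqrt{\log n\log\log n}$\\
2025 & Duan-Mao-Mao-Shu-Yin & \cite{dmmsy25} & D & D & $m\log^{2/3}n$\\
2026 & Duan-Mao-Shu-Yin & \cite{dmsy26} & D & D & $m\sqrt{\log n}+\sqrt{mn\log n\log\log n}$\\
2026 & Hu-Song & \cite{hs26} & D & D & $m\sqrt{\log n}(\log\log n)^{1/4}$\\
2026 & Gholami-Hajiaghayi & \cite{gh26} & U & R & $m+n\log\log\log n$\\
2026 & This work & Theorem~\ref{thm:informal} & D & R & $m+n\log^{6/7}n$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Our Results}

We lower the vertex term of the Fibonacci-heap bound and keep its edge term linear.

\begin{theorem}[Informal version of Theorem~\ref{thm:formal}]\label{thm:informal}
In a directed graph with $n$ vertices, $m$ edges, and arbitrary nonnegative real weights, the exact distances from a source can be computed with comparisons and additions in $O(m+n\log^{6/7}n)$ expected time.
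\end{theorem}

Thus Dijkstra's algorithm is asymptotically optimal only when $m=\Omega(n\log n)$, and SSSP takes linear time when $m=\Omega(n\log^{6/7}n)$. The theorem improves on~\cite{dmsy26,hs26} when $m=\omega(n\log^{5/14}n)$. It does not improve the case $m=O(n)$, where we leave open whether $o(n\sqrt{\log n})$ time is possible. We also do not know how to remove the randomization.

The recursive algorithms above split the distance axis into nested intervals, with about $2^t$ subintervals at each level. Placing a key in its subinterval costs $t$ comparisons, and they pay this once per edge. We pay it for few edges. We sample some vertices as \emph{hubs}. A vertex deposits its tentative distance with a neighboring hub, and one queue item stands for all the depositors. This item is cheap while the hub's own distance lies in the current interval, because a hub lies in only one interval per level. The algorithm cannot test that condition, since the hub may not have been reached yet. It therefore lets a vertex charge only a limited number of queue operations to each hub. Once a vertex has used up all its hubs, sampling shows that few of its neighbors lie in the current interval, and we can pay for those edges one by one. A second ingredient is a layered queue that decreases a key in constant time without searching for the level at which the key belongs.

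The recursion with partial calls is from~\cite{dmmsy25}. Local searches and groups formed from trees are from~\cite{dmsy26}. Lazily sorted adjacency lists go back to Spira~\cite{spira73}, sampled vertices are used for undirected graphs in~\cite{dmsy23}, and heaps layered by insertion time appear in~\cite{hhrrt24}. We also recall an informal 2026 announcement of an algorithm called C-HD, for which we have no citable version. As we recall it, its bound at intermediate densities is $O(m\log(2+m/n)+m^{1/3}(n\log n)^{2/3})$, which is not linear for any $m=o(n\log n)$. From it we take the idea of counting unimproved heads toward the size limit of a local search. To our knowledge, the hub mechanism and the queue of Section~\ref{sec:queue} are new.

\section{Preliminaries}

This section fixes notation and the model, and states the two results that we use without proof.

\paragraph{Notation.}
We write $\lg$ for the base-two logarithm. The input is a directed graph $G=(V,E)$ with weights $w:E\to\R_{\ge0}$ and a source $s$. Two vertices are \emph{neighbors} if an edge joins them in either direction. A minimum over the empty set is $\infty$.

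\paragraph{Computational model.}
Weights and their sums can be copied, added, and compared in constant time. Identifiers, pointers, and counters occupy words of $O(\log(n+m))$ bits with the usual operations. Drawing a random word takes constant time. Expectations are over these draws, for a fixed input.

\paragraph{Heaps and trees.}
All heaps are Fibonacci heaps unless stated otherwise.

\begin{lemma}[Fredman and Tarjan~\cite{ft87}; Sandlund and Zhang~\cite{sz22}]\label{lem:heap}
Fibonacci heaps support insertion, melding, decrease-key, and find-min in $O(1)$ amortized time. The $r$ smallest items of a heap of size $N$ can be removed in $O(r\log(2+N/r))$ amortized time.
\end{lemma}

\begin{lemma}[Tree partition~\cite{dmsy26,hs26}]\label{lem:partition}
Let $k\ge2$. The edges of a tree with at least $k$ vertices can be partitioned in linear time into subtrees, each with at least $k$ and fewer than $3k$ vertices.
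\end{lemma}

\section{Proof of Theorem~\ref{thm:informal}}

Sections~\ref{sec:labels}--\ref{sec:engine} describe the labels, the hubs, the queue, the local searches, and the recursion. Section~\ref{sec:correct} proves correctness, which holds for every choice of hubs. Section~\ref{sec:partial} shows that calls that stop early affect few vertices. Section~\ref{sec:released} contains the sampling argument. Section~\ref{sec:count} counts the expensive operations, and Section~\ref{sec:total} adds up the costs.

\subsection{Labels, parameters, and vertex states}\label{sec:labels}

We first bound the degrees. Discard unreachable vertices and loops, and keep only the lightest of any parallel edges. Suppose $n_0$ vertices remain. If at least $n_0\lg n_0$ edges remain, or if $n_0$ is below an absolute constant, Dijkstra's algorithm takes linear time. Otherwise, replace each vertex that has more than $\lg n_0$ incident edges by a zero-weight cycle, and give each cycle vertex at most $\lfloor\lg n_0\rfloor-2$ of those edges. This preserves distances and increases the numbers of vertices and edges by constant factors. From now on, $n$ and $m$ refer to the resulting simple graph.

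\begin{definition}[Parameters]\label{def:parameters}
Let $g:=\lceil\lg n\rceil$, so each vertex has at most $g$ incident edges. Let $k$ be the least power of two with $k^7\ge g$, and put
\[
t:=k^2,\qquad K:=t^2,\qquad L:=\lceil g/t\rceil,\qquad M_\ell:=2^{\ell t},\qquad \Lambda_\ell:=g^{10}M_{\ell+1}.
\]
We assume $n$ is large enough that $3\le\lg g\le k$, $\,t\le g$, $\,L+1\le g$, and $2^t\ge g^{20}$.
\end{definition}

Zero weights create ties, which we break by hop count and endpoint.

\begin{definition}[Labels]
The \emph{label} of a walk from $s$ is the triple of its weight, its number of edges, and its last vertex. Labels are ordered lexicographically. If $a$ ends at $u$ and $e=(u,v)$, then $a\oplus e$ is the label of the extended walk. Let $d(v)$ be the least label of a walk to $v$. The algorithm stores a label $\lambda(v)\ge d(v)$, or $\infty$, and only ever decreases it. We call $v$ \emph{exact} if $\lambda(v)=d(v)$.
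\end{definition}

We have $a\oplus e>a$, and extension along $e$ preserves the order of labels. Every prefix of a walk attaining $d(v)$ attains the least label at its own endpoint. Sorting the edges out of $u$ by weight and then by head sorts the labels $a\oplus e$ for every $a$. Stored labels belong to simple paths, since a walk that revisits a vertex has a larger label than its earlier visit.

\begin{definition}[Calls and vertex states]
The algorithm keeps a \emph{clock} $\theta$, initially $d(s)$. Each recursive call $X$ has a level in $\{0,\ldots,L\}$, a bound $B_X$, and an input set $S_X$. Let $A_X$ and $A'_X$ be the clock values at its start and end, and put $I_X:=[A_X,A'_X)$. The call \emph{contains} $v$ if $d(v)\in I_X$. It is \emph{full} if $A'_X=B_X$ and \emph{partial} otherwise.

A vertex with a finite label is \emph{pending}, \emph{deferred} in some active call, or \emph{settled}. Initially $s$ is pending with label $d(s)$ and all other labels are $\infty$. To \emph{settle} $u$, mark it settled and examine each edge $e=(u,v)$. If $\lambda(u)\oplus e<\lambda(v)$, then $v$ is \emph{improved}: it takes this label and becomes pending. Let $U_X$ be the number of vertices settled during $X$.

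A pending vertex may have a \emph{holder}, which is a mailbox or a group as defined below. The holder is cleared whenever the label or the state of the vertex changes.
\end{definition}

\subsection{Hubs, links, and strikes}\label{sec:links}

A vertex may use a neighboring hub until it has caused too many queue operations there. Strikes record those operations.

\begin{definition}[Links]\label{def:links}
Each vertex is a \emph{hub} independently with probability $1/K$. Let $T$ be the set of hubs. A \emph{link} of $v$ is a pair $(v,z)$ in which $z$ is a hub and a neighbor of $v$. Let $p$ be the number of links, so $\E[p]\le2m/K$.

The algorithm places \emph{strikes} on links, each on behalf of a call, and withdraws some of them. The \emph{load} of a link is the number of strikes presently on it. A vertex has at most one \emph{current} link, and initially none. It is \emph{linked} if its current link has load below $4t$ or some link of it has load below $2t$. Otherwise it is \emph{unlinked}.

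For a linked vertex, $\textsc{Choose}(v)$ returns the current link if its load is below $4t$. Otherwise it makes a link of load below $2t$ current and returns that link.
\end{definition}

Every link of an unlinked vertex has load at least $2t$. Each vertex keeps a list of its links of load below $2t$, so all these operations take constant time.

\subsection{Mailboxes and the layered queue}\label{sec:queue}

A decreased key may lie below the bounds of many active calls, and we cannot afford to find out how many. We instead put a copy at the deepest level and let it rise as calls return. Copies that will be discarded at the same moment share a heap, so they never have to be deleted individually.

\begin{definition}[Mailboxes, tokens, and groups]
Each hub has a \emph{shared mailbox}, and each vertex has a \emph{private mailbox}. A mailbox $Q$ is a heap with at most one \emph{entry} per vertex. Its least key is $\min Q$. An entry stays in $Q$ until it is extracted, even if $Q$ ceases to be the holder of its vertex.

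Each mailbox has a stack of \emph{tokens}. A token has a key, a fixed \emph{home} $h$, and a current \emph{level} $\ell<h$. It is stored in the heap $H[\ell][h]$. Initially each mailbox has one token, with key $\infty$, in $H[L][L+1]$.

A \emph{group} is a list of vertices, called its members, sorted by the labels they had when the group was formed. Its key is the stored label of its first remaining member. The groups of the active call of level $\ell$ are stored in $H[\ell][0]$. Tokens and groups are called \emph{items}.
\end{definition}

Algorithm~\ref{alg:queue} gives the operations. Each is executed by the deepest active call, whose level is $\ell\ge1$.

\begin{algorithm}[!ht]
\caption{The layered queue}\label{alg:queue}
\begin{algorithmic}[1]
\Procedure{Offer}{$v$}
\State If $v$ is linked, let $(v,z)\gets\textsc{Choose}(v)$ and let $Q$ be the shared mailbox of $z$. Otherwise let $Q$ be the private mailbox of $v$.
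\State Insert or decrease the entry of $v$ in $Q$ to $\lambda(v)$. Make $Q$ the holder of $v$.
\State Let $j$ be the level of the top token of $Q$. If $j>\ell$, let $Y$ be the active call of level $j-1$.
\If{$j=\ell$ or $\lambda(v)\ge B_Y$}
\State Lower the key of the top token to $\lambda(v)$ if this is smaller.
\Else
\State Push a token with key $\lambda(v)$ and home $j$, stored in $H[\ell][j]$. It is \emph{opened for} $Y$.
\State If $Q$ is shared, place a \emph{token strike} on $(v,z)$ for $Y$.
\EndIf
\EndProcedure
\Procedure{Lift}{} \Comment{A child of level $\ell-1\ge1$ has just returned}
\State Meld $H[\ell-1][h]$ into $H[\ell][h]$ for each $h>\ell$.
\For{each token in $H[\ell-1][\ell]$}
\State \emph{Close} it: pop it from the stack of its mailbox $Q$.
\State If $\min Q$ is at most the key of the new top token, set that key to $\min Q$ and withdraw the strike, if any, placed with the closed token. Otherwise the closing \emph{fails}.
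\EndFor
\State Discard the contents of $H[\ell-1][\ell]$ and $H[\ell-1][0]$.
\EndProcedure
\Procedure{Pull}{$B$} \Comment{Prepares the next child $Y$}
\State $B'\gets$ the minimum of $B$ and the $M_\ell$-th smallest key at level $\ell$ ($\infty$ if there is none).
\State Remove the items of level $\ell$ with keys below $B'$. These items are \emph{pulled}.
\For{each pulled token, with mailbox $Q$}
\State Extract the entries of $Q$ below $B'$. Reinsert the token in its heap with key $\min Q$.
\State If $Q$ is shared and some entry was extracted, place a \emph{pull strike} for $Y$ on the link of one extracted entry.
\EndFor
\For{each pulled group}
\State Extract its members with stored labels below $B'$.
\State Drop leading members that it no longer holds. Reinsert the group if it is nonempty.
\EndFor
\State $S'\gets$ the vertices extracted from their own holders. Clear these holders. \Return $(B',S')$.
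\EndProcedure
\end{algorithmic}
\end{algorithm}

We regard the child $Y$ as active from the moment its pull strikes are placed. A pull is \emph{large} if $B'<B$.

\begin{lemma}[Queue structure and costs]\label{lem:queue}
The following hold.
\begin{itemize}
\item[(a)] A token opened for $Y$ is closed when $Y$ returns. Until then it lies directly on a token at the level of the parent of $Y$. A mailbox has at most one token per level, and at most one of its tokens is opened for any one call.
\item[(b)] \textsc{Offer} takes $O(1)$ amortized time. \textsc{Lift} takes $O(g)$ amortized time plus $O(1)$ per closed token.
\item[(c)] A large pull removes at least $M_\ell/2$ items. A pull that removes $r$ of the $N$ items at its level finds them in $O(r\log(2+gN/r)+g^3)$ amortized time.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
A token opened for $Y$ starts at or below the level of $Y$. It rises one level whenever the call at its level returns, until $Y$ returns and it is closed. The token beneath it does not move in the meantime, because the parent of $Y$ is active. So levels strictly decrease up each stack. While $Y$ is active, the top token stays below the level of the parent of $Y$, and no second token is opened for $Y$.

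{\bf Proof of Part (b).}
We only need to find the level of a token in constant time. Each token records the call that created it. When a call returns, we merge its set of calls with that of its parent, relabeling the smaller set. The level of a token is the level of the active call in its creator's set. A query takes constant time. Relabeling takes $O(g)$ amortized time per call, since there are polynomially many calls (Section~\ref{sec:total}).

{\bf Proof of Part (c).}
A finite key is a label of one vertex, and that vertex can use at most $g+1$ mailboxes and one group of a given level. So at most $g+2$ items of a level share a finite key. A large pull therefore removes at least $M_\ell-g-2\ge M_\ell/2$ items.

A level has at most $g$ heaps. To find its $r'$ smallest items, remove a batch of the $\lceil r'/g\rceil$ smallest items from each heap. Then, $g$ times, remove another batch from the nonempty heap whose latest batch has the smallest maximum. Let $y$ be the smallest such maximum at the end. Every item still in a heap is at least $y$. The $g$ batches that were followed by another batch are at most $y$ and have at least $r'$ items together. Linear-time selection therefore finds the $r'$ smallest among the removed items. The same is clear if all heaps run empty. Reinsert the items that are not needed. By Lemma~\ref{lem:heap}, this costs $O((r'+g)\log(2+gN/r')+g^2)$.

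Try $r'=1,2,4,\ldots$ until the $r'$-th smallest key is at least $B$ or $r'=M_\ell$. There are $O(g)$ trials, and the last has $r'\le2r+O(g)$. Summing gives the bound.
\end{proof}

\subsection{Local searches and groups}\label{sec:groups}

Each call of positive level first organizes its input. A search from an unlinked vertex either joins that vertex to a tree or finds everything it can improve below the bound. In the second case the search is \emph{exhausted}. Only exhausted searches change stored labels.

\begin{algorithm}[!ht]
\caption{Local searches and groups for a call $X$}\label{alg:group}
\begin{algorithmic}[1]
\Procedure{LocalSearch}{$x,B,F$}
\State $C\gets\{x\}$; $\mu(x)\gets\lambda(x)$. Mark $x$ waiting.
\While{some vertex is waiting}
\State Let $u$ be the waiting vertex with least $\mu(u)$. Mark it \emph{expanded} instead.
\For{each edge $e=(u,v)$ with $\mu(u)\oplus e<B$ and $\lambda(v)\ge\theta$}
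\If{$v\notin C$}
\State Add $v$ to $C$ with discovery edge $e$; $\mu(v)\gets\lambda(v)$.
\State If $v\in F$, or $v$ is linked, or $|C|=k$, add $C$ and its discovery edges to $F$ and \Return.
\EndIf
\State If $\mu(u)\oplus e<\mu(v)$, set $\mu(v)\gets\mu(u)\oplus e$ and mark $v$ waiting.
\EndFor
\EndWhile
\State For each expanded $u$, set $\lambda(u)\gets\mu(u)$ and make $u$ deferred in $X$.
\EndProcedure
\Procedure{Group}{$B,S$}
\State $F\gets$ the empty forest.
\For{each $x\in S$ that is, at its turn, pending and not in $F$}
\State If $x$ is linked, add $x$ to $F$ as a new tree. Otherwise run \Call{LocalSearch}{$x,B,F$}.
\EndFor
\State Split each tree with at least $k$ vertices by Lemma~\ref{lem:partition}. Each subtree is a \emph{cluster}.
\State For each smaller tree, apply \textsc{Choose} to its linked vertex, which selects a hub.
\State For each selected hub $z$, the trees that selected $z$ together form a \emph{cluster of $z$}. Place a \emph{group strike} for $X$ on one of the links that selected $z$.
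\State Assign each pending vertex of $S$ to one cluster containing it. The vertices assigned to a cluster form a group, which becomes their holder. Insert the nonempty groups at this level.
\EndProcedure
\end{algorithmic}
\end{algorithm}

The searches read edges in sorted order. When $u$ is expanded for the first time, we build a binary heap of those edges out of $u$ whose heads have labels at least $\theta$, ordered by weight and head. Edges move from this heap to the end of a sorted list as they are needed. An expansion reads the list and then the heap. It stops at the first edge with $\mu(u)\oplus e\ge B$ and leaves that edge in place. A listed edge whose head has a label below $\theta$ is deleted from the list for good. We call the building, moving, and deleting \emph{list maintenance}.

\begin{lemma}[Forest]\label{lem:forest}
In procedure \textnormal{\textsc{Group}}, the following hold.
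\begin{itemize}
\item[(a)] $F$ is a forest, and the tail of each of its edges is unlinked during the searches. A tree with fewer than $k$ vertices has exactly one linked vertex. Every vertex of $S$ ends up deferred or held by a group, and a group has at most $g^2$ members.
\item[(b)] With $q$ exhausted searches, the time is $O(k|S|+k|F|+k^2q)$, apart from list maintenance.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
No load changes during the searches. A search stops at its first linked vertex or forest vertex. So it expands only unlinked vertices, and its discovery tree meets $F$ in at most one vertex. A new tree has either $k$ vertices or one linked vertex, and later attachments add only unlinked vertices. A vertex of $S$ that never enters $F$ was expanded by an exhausted search and is deferred. A cluster has fewer than $3k$ vertices or consists of at most $g$ trees with fewer than $k$ vertices each.

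{\bf Proof of Part (b).}
Vertices are expanded in increasing order of $\mu$, so each is expanded at most once per search. Every edge handled by the inner loop has its head in $C$, and the graph is simple. A search therefore costs $O(|C|^2)$ with $|C|\le k$. A search that is not exhausted adds at least $|C|/2$ vertices to $F$. Sorting the groups costs $O(\log g)=O(k)$ per member.
\end{proof}

\subsection{The recursive engine}\label{sec:engine}

The algorithm samples the hubs, creates the mailboxes, and runs $\textsc{Search}(L,\infty,\{s\})$ from Algorithm~\ref{alg:search}. Each call returns the pending vertices for which its parent must find holders.

\begin{algorithm}[!ht]
\caption{The recursive engine}\label{alg:search}
\begin{algorithmic}[1]
\Procedure{Search}{$\ell,B,S$} \Comment{This call is $X$}
\If{$\ell=0$}
\State Put $S$ in a new heap keyed by $\lambda$.
\While{the heap minimum is below $B$ and $X$ has settled fewer than $\Lambda_0$ vertices}
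\State Extract the minimum and settle it. Insert or decrease every improved vertex.
\EndWhile
\State $\theta\gets$ the minimum of $B$ and the heap minimum. \Return the vertices left in the heap.
\EndIf
\State \Call{Group}{$B,S$}
\While{$\theta<B$ and fewer than $\Lambda_\ell$ vertices have been settled during $X$}
\State $(B',S')\gets\Call{Pull}{B}$; $R\gets\Call{Search}{\ell-1,B',S'}$.
\State If $\ell\ge2$, run \textsc{Lift}. Then run \Call{Offer}{$v$} for each $v\in R$.
\EndWhile
\State Settle every vertex that is deferred in $X$ and has a label below $\theta$.\label{line:deferred}
\State Make every other vertex deferred in $X$ pending.\label{line:undefer}
\State \Return the vertices improved in line~\ref{line:deferred}, made pending in line~\ref{line:undefer}, or still held by a group of $X$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{A simultaneous correctness induction}\label{sec:correct}

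The labels are correct because the queue delivers every pending vertex before the clock passes its label. We prove these two facts together.

\begin{lemma}[Invariants]\label{lem:invariants}
The following hold throughout the execution.
\begin{itemize}
\item[(a)] Settled vertices are exact. Let $e=(u,v)$. If $u$ is settled, or if $u$ is deferred in $X$ and $\lambda(u)\oplus e<B_X$, then $\lambda(v)\le\lambda(u)\oplus e$.
\item[(b)] The clock never decreases and is at most the bound of every active call. No pending vertex has a label below $\theta$, and every $v$ with $d(v)<\theta$ is exact.
\item[(c)] The key of a top token is at most the minimum of its mailbox. Every item has key at least $\theta$. If $Y$ is an active child of $X$, every item at the level of $X$ has key at least $B_Y$.
\item[(d)] At the start of a call $X$, the input $S_X$ is the set of all pending vertices with labels below $B_X$, and $\theta<B_X$.
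\end{itemize}
\end{lemma}
\begin{proof}
We induct on the steps of the execution.

\paragraph{Step 1: A criterion for exactness.}
Suppose $c$ is at most every active bound and no pending vertex has a label below $c$. Then every $v$ with $d(v)<c$ is exact. Indeed, follow a walk attaining $d(v)$. Its first vertex is exact. An exact vertex on it has a label below $c$, so it is settled or deferred, and (a) makes the next vertex exact.

\paragraph{Step 2: Queue operations.}
An offered vertex is pending, so its label is at least $\theta$. \textsc{Offer} lowers a token above the deepest level only to a value that is at least the bound of the active call one level below that token. A token opened for $Y$ has key below $B_Y$, while all other entries of its mailbox are at least $B_Y$. So the new key is the mailbox minimum. \textsc{Lift} leaves each uncovered token with key at most $\min Q$. Here $\min Q\ge\theta$, because $\min Q$ is at least the key of the closed token. After a pull, every key at its level is at least $B'$. Thus (c) is preserved.

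When a pull begins, every pending vertex has a holder. The key of that group, or of the top token of that mailbox, is at most the label of the vertex. Items above the current level have keys at least $B$. Hence the pull collects all pending vertices with labels below $B'$. Either $B'=B>\theta$, or the pull is large and removes a key in $[\theta,B')$. This proves (d).

\paragraph{Step 3: Exhausted searches.}
Let $u$ be expanded, and let $e=(u,v)$ satisfy $\mu(u)\oplus e<B_X$. If $\lambda(v)<\theta$, then $\lambda(v)<\mu(u)\oplus e$, because the root's label is at least $\theta$. Otherwise the search ends with $\mu(v)\le\mu(u)\oplus e$, and then $\lambda(v)=\mu(v)$ after the labels are written. So (a) holds for the newly deferred vertices. Lowering labels preserves (a) for the other edges.

\paragraph{Step 4: Settling and advancing the clock.}
By (d), the heap of a level-zero call contains every pending vertex with label below its bound. Step~1, with $c$ equal to the heap minimum, shows that each extracted vertex is exact. It also gives (b) for the new clock value. That value is at most the bound of the call, so all items remain at least $\theta$.

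The vertices settled in line~\ref{line:deferred} are exact by (b). A vertex that they improve was not exact, so its new label is at least $\theta$. The vertices in line~\ref{line:undefer} also have labels at least $\theta$.
\end{proof}

The invariants determine the range of distances with which a call works.

\begin{lemma}[Return contract]\label{lem:contract}
The algorithm terminates with every vertex exact. For a call $X$ of level $\ell$, the following hold.
\begin{itemize}
\item[(a)] Every vertex of $S_X$, and every vertex discovered by a local search of $X$, satisfies $A_X\le d(v)<B_X$. The call contains every vertex settled during it.
\item[(b)] If $\ell\ge1$, the intervals of the children of $X$ partition $I_X$. The intervals of distinct calls of one level are disjoint.
\item[(c)] We have $|S_X|\le g^2M_{\ell+1}$ and $U_X\le3\Lambda_\ell$. If $X$ is partial, then $U_X\ge\Lambda_\ell$.
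\end{itemize}
\end{lemma}
\begin{proof}
A vertex with $\lambda(v)\ge\theta$ has $d(v)\ge\theta$ by Lemma~\ref{lem:invariants}-(b). This gives the lower bounds in (a). The upper bounds come from walks with labels below $B_X$, or below $A'_X$ for settled vertices. Part (b) holds because only level-zero calls move the clock.

A pull removes fewer than $M_{\ell+1}$ items, each of which yields at most $g^2$ vertices. This bounds $|S_X|$. A partial call stops only at its limit $\Lambda_\ell$. It exceeds the limit by at most the $3\Lambda_{\ell-1}$ vertices of its last child and its own $k|S_X|$ deferred vertices. This proves (c).

A partial child settles a vertex, and a full child strictly advances the clock to a stored label or to $\infty$. So every loop terminates. Since $\Lambda_L>n$, the top call is full and ends with $\theta=\infty$.
\end{proof}

A pulled token may find no entry below the new bound. We call this an \emph{empty pull} of the token and trace it to a failed closing.

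\begin{lemma}[Failed closings]\label{lem:failed}
The following hold.
\begin{itemize}
\item[(a)] Suppose an offer of $v$ opens a token for $Y$ and its closing fails. Then the entry of $v$ was extracted from this mailbox by a pull during $Y$.
\item[(b)] Each mailbox has at most as many empty pulls as failed closings.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
The entry is below $B_Y$. The token beneath has key at least $B_Y$ by Lemma~\ref{lem:invariants}-(c). If the entry were still present, the closing would succeed.

{\bf Proof of Part (b).}
Opening a token, pulling it, and closing one successfully all leave the top key equal to $\min Q$. Offers preserve this equality. An empty pull requires the top key to be smaller than $\min Q$, which only a failed closing can bring about, and the pull restores equality.
\end{proof}

\subsection{Partial calls and exceptional vertices}\label{sec:partial}

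A partial call may handle vertices that it does not contain. Since its input is much smaller than the number of vertices it settles, we can set all such input vertices aside.

\begin{definition}[Exceptional vertices]
For a partial call $Y$, let $E_Y$ consist of the vertices extracted from mailboxes and groups by the pull that created $Y$, together with the vertices discovered by its local searches. A vertex is \emph{exceptional} if it lies in some $E_Y$, and \emph{ordinary} otherwise.
\end{definition}

\begin{lemma}[Cost of partial calls]\label{lem:partial}
The following hold, where $\ell(Y)$ is the level of $Y$.
\begin{itemize}
\item[(a)] Over all partial calls, $\sum_Y M_{\ell(Y)+1}\le n/g^9$ and $\sum_Y|E_Y|\le n/g^6$.
\item[(b)] Each offer of an ordinary vertex corresponds to a distinct incoming edge, whose tail was settled by the child that has just returned. There are at most $m+n$ offers in all, of which at most $2n/g^5$ are offers of exceptional vertices.
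\item[(c)] The level of a call $X$ holds at most $|S_X|+(g+3)U_X$ items during $X$.
\end{itemize}
\end{lemma}
\begin{proof}
There are at most $n/\Lambda_\ell$ partial calls of level $\ell$ by Lemma~\ref{lem:contract}, and there are at most $g$ levels. Also $|E_Y|\le kg^2M_{\ell(Y)+1}$. This proves (a).

A vertex returned by $Y$ was improved when $Y$ settled one of its in-neighbors, or else $Y$ is partial and the vertex lies in $E_Y$. Each vertex is settled at most once. This proves (b).

The same counts within the subtree of $X$ show that at most $(g+1)U_X$ offers occur during $X$. Each opens at most one token. The other items are the groups of $X$ and, at the top level, at most $2n$ initial tokens. The top call settles all $n$ vertices, which gives (c).
\end{proof}

\subsection{Unlinked vertices have few nearby neighbors}\label{sec:released}

The load limit bounds the total number of strikes that remain. Separately, each hub can receive only a few strikes for any one call.

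\begin{lemma}[Strike bounds]\label{lem:strikes}
The following hold.
\begin{itemize}
\item[(a)] Every load is always at most $4t+1$. Hence at most $(4t+1)p$ strikes are never withdrawn.
\item[(b)] For each hub $z$ and call $Y$, at most three strikes are placed for $Y$ on links to $z$.
\end{itemize}
\end{lemma}
\begin{proof}
Token strikes and group strikes are placed only on links of load below $4t$. A pull strike consumes the entry of its link, and that entry can be created only while the load is below $4t$. So the load is at most $4t$ whenever the entry exists, and at most $4t+1$ always. For (b), there is at most one strike of each kind. For token strikes and pull strikes this follows from Lemma~\ref{lem:queue}-(a).
\end{proof}

Some strikes are placed for calls that turn out not to contain the vertex. The following notions, used only in the analysis, separate them from the others.

\begin{definition}[Stages and release]
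Let $v$ be ordinary. It is \emph{ahead} while $d(v)\ge\theta$. During that time its \emph{stage} is the deepest active call that contains it. The stage only moves down, so $v$ has at most $L+1$ stages.

A strike on a link of $v$ is \emph{accurate} if its call contains $v$. The vertex is \emph{released} at the first moment at which it is ahead and each of its links carries at least $t$ accurate strikes. Let $X_v$ be its stage at that moment, and let $W(v)$ be the set of its neighbors contained in $X_v$. If $v$ is never released, put $W(v):=\varnothing$. Write $W:=\sum_v|W(v)|$, summed over ordinary vertices.
\end{definition}

An accurate strike is not withdrawn while its vertex is ahead, because its call is still active.

\begin{lemma}[Ordinary vertices]\label{lem:ordinary}
For an ordinary vertex $v$, the following hold.
\begin{itemize}
\item[(a)] An entry of $v$ is extracted only when $v$ is no longer ahead or when a new stage of $v$ begins. If an offer of $v$ opens a token for $Y$ and its closing fails, then $Y$ contains $v$.
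\item[(b)] While $v$ is ahead, every inaccurate strike on its links is a token strike for an active call.
\item[(c)] Suppose $v$ is unlinked during the local searches of a call $X$ that contains $v$. Then $v$ has been released, and $I_X\subseteq I_{X_v}$.
\item[(d)] After its release, $v$ is offered at most $|W(v)|$ times.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
A pull that extracts an entry of $v$ creates a full call $Y'$, since $v$ is ordinary. So $d(v)<B_{Y'}=A'_{Y'}$. If $v$ is ahead, then $Y'$ contains it. For a failed closing, Lemma~\ref{lem:failed}-(a) gives such a call $Y'$ below $Y$, so $d(v)<A'_Y$. Also $d(v)\ge A_Y$, because $v$ was pending during $Y$.

{\bf Proof of Part (b).}
Pull strikes are accurate by Part (a). A group strike for $X$ concerns a vertex of the forest of $X$. Then $X$ is full, and Lemma~\ref{lem:contract}-(a) makes the strike accurate. A token strike remains after its call returns only if the closing fails, and then it is accurate by Part (a).

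{\bf Proof of Part (c).}
All active calls contain $v$, so all its strikes are accurate by Part (b). Each of its links has load at least $2t$. Thus $v$ has been released, and $X$ is $X_v$ or a descendant of $X_v$.

{\bf Proof of Part (d).}
At such an offer $v$ is pending, so it is ahead and $X_v$ is active. The child that has just returned is therefore a descendant of $X_v$. By Lemma~\ref{lem:partial}-(b), the offer corresponds to a distinct in-neighbor settled by that child, and this in-neighbor lies in $W(v)$.
\end{proof}

We can now bound $W$. Few hubs lie in the sets $W(v)$, because each of them has absorbed many strikes. Sampling then bounds the sets themselves.

\begin{lemma}[Nearby neighbors]\label{lem:near}
We have $\E[W]=O(nK+nL/t)$.
\end{lemma}
\begin{proof}
Let $z\in W(v)$ be a hub. When $v$ is released, the link $(v,z)$ carries at least $t$ accurate strikes. Their calls are $X_v$ or ancestors of $X_v$, so they all contain $z$. At most $L+1$ calls contain $z$. By Lemma~\ref{lem:strikes}-(b),
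\begin{equation}\label{eq:hubs}
\sum_v|W(v)\cap T|\le\frac{3(L+1)|T|}{t}.
\end{equation}

The interval $I_{X_v}$ depends on the sample, so we treat all intervals at once. List the neighbors $u$ of $v$ with $d(u)>d(v)$ in increasing order of $d$. This order does not depend on $T$. Let $Z_j$ be the number of hubs among the first $j$, and put $D^+_v:=\max_{j\ge0}(j-2KZ_j)$. We have
\[
e^{1/(2K)}\Bigl(1-\frac{1-e^{-1}}{K}\Bigr)\le1,
\]
so $\exp(j/(2K)-Z_j)$ is a nonnegative supermartingale starting at $1$. The maximal inequality gives $\Pr[D^+_v\ge x]\le e^{-x/(2K)}$, and hence $\E[D^+_v]\le2K$. Define $D^-_v$ in the same way from the other neighbors in decreasing order.

Since $I_{X_v}$ is an interval containing $d(v)$, the set $W(v)$ is a prefix of each of the two lists combined. Thus
\[
|W(v)|\le2K|W(v)\cap T|+D^+_v+D^-_v.
\]
Sum over $v$, apply Eq.~\eqref{eq:hubs}, and use $\E|T|=n/K$.
\end{proof}

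\subsection{Counting the expensive operations}\label{sec:count}

Pulling an item will cost $O(t)$. We count pulled items separately for shared mailboxes, private mailboxes, and groups.

\begin{lemma}[Pulled items]\label{lem:pulled}
Over the whole execution, the following hold.
\begin{itemize}
\item[(a)] Tokens of shared mailboxes are pulled $O(tp)$ times.
\item[(b)] Tokens of private mailboxes are pulled $O(m/t+W+n)$ times.
\item[(c)] Groups are pulled $O(tp+W+nL/k+n)$ times.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
A nonempty pull places a pull strike. An empty pull is charged to a failed closing by Lemma~\ref{lem:failed}-(b), and that closing leaves a token strike. Neither strike is ever withdrawn, so Lemma~\ref{lem:strikes}-(a) applies.

{\bf Proof of Part (b).}
Each offer creates at most one entry and one token. By Lemmas~\ref{lem:failed}-(b) and~\ref{lem:partial}-(b), the exceptional vertices contribute $O(n)$ pulls. Fix an ordinary $v$, and call a stage \emph{private} if during it $v$ is offered to its private mailbox.

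\paragraph{Step 1: Each private stage accounts for at most two pulls.}
By Lemma~\ref{lem:ordinary}-(a), an entry is not extracted before the stage in which it was created is over. So each private stage creates at most one entry and accounts for at most one nonempty pull.

By the same lemma, a token whose closing fails was opened for a call that contains $v$. Suppose such a token is opened during stage $C$. For the rest of the stage it stays on the stack, at or below the level of $C$. Every later token of this stage is then opened for a proper descendant of $C$, which does not contain $v$. So each private stage accounts for at most one failed closing, and hence at most one empty pull.

\paragraph{Step 2: Count the private stages.}
At most $|W(v)|$ stages have an offer after the release, by Lemma~\ref{lem:ordinary}-(d). Consider instead an offer to the private mailbox before the release, during stage $C$. Some link has fewer than $t$ accurate strikes, but its load is at least $2t$. By Lemma~\ref{lem:ordinary}-(b), it carries more than $t$ token strikes for active calls that do not contain $v$. These calls are proper descendants of $C$ and began during this stage. So $v$ has been offered more than $t$ times in this stage. By Lemma~\ref{lem:partial}-(b), the number of such stages is at most the in-degree of $v$ divided by $t$. Summing over $v$ proves (b).

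{\bf Proof of Part (c).}
Every pull of a group removes a member. So the groups of partial calls are pulled $O(n)$ times in total by Lemma~\ref{lem:partial}-(a). The same lemma bounds the items pulled for partial children. It remains to count pulls made by a full call $X$ for its full children. By Lemma~\ref{lem:contract}, each vertex of the forest of $X$ lies in exactly one child of $X$.

\paragraph{Step 1: Reduce to the children that meet a cluster.}
Suppose a group is pulled for the children $Y_1,Y_2,\ldots$ in this order. Let $v_i$ be the member that gives its key at the $i$-th pull. This vertex was pending at the start of $Y_{i-1}$, or of $X$ if $i=1$. If $Y_i$ is full, then $d(v_i)<A'_{Y_i}$. So $v_i$ lies in a child between $Y_{i-1}$ and $Y_i$ inclusive. Each child is in this range for at most two values of $i$. The number of pulls is therefore at most twice the number of children that meet the cluster.

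\paragraph{Step 2: Count the cut edges.}
An edge of the forest of $X$ is \emph{cut} if its endpoints lie in different children. An edge is cut in at most one call. If its tail $u$ is ordinary, its head lies in $W(u)$ by Lemmas~\ref{lem:forest}-(a) and~\ref{lem:ordinary}-(c). At most $n/g^5$ edges have exceptional tails. So there are $O(W+n)$ cut edges.

A cluster obtained from Lemma~\ref{lem:partition} meets at most one more child than it has cut edges. The forests of the full calls of one level are vertex-disjoint, so there are $O(nL/k)$ such clusters.

\paragraph{Step 3: Count the children that meet the cluster of a hub.}
Apart from one child per cut edge, a cluster of $z$ meets only the children that contain its linked vertices. Let $Y$ be such a child, containing the linked vertex $u$.

If some call in the subtree of $Y$ has a cluster of $z$, charge the pair $(z,Y)$ to the group strike of a topmost such call $X'$. The parent of $Y$ is the nearest proper ancestor of $X'$ with a cluster of $z$, so this strike is charged once. Otherwise, charge $(z,Y)$ to the link $(u,z)$. Two calls charged to this link both contain $u$, so one lies below the other. The parent of the lower one has a cluster of $z$ and lies in the subtree of the higher one, which is a contradiction. So the link is charged once.

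Group strikes are never withdrawn, so there are $O(tp)$ charges by Lemma~\ref{lem:strikes}-(a).
\end{proof}

Three other operations take more than constant time: extracting a mailbox entry, running an exhausted search, and moving an edge to a sorted list.

\begin{lemma}[Entries, searches, and lists]\label{lem:other}
The following hold.
\begin{itemize}
\item[(a)] The mailboxes receive $O(nL+m/t+p)$ entries in total.
\item[(b)] There are $O(n+W)$ exhausted searches.
\item[(c)] List maintenance takes $O(m+n+kW)$ time.
\end{itemize}
\end{lemma}
\begin{proof}
{\bf Proof of Part (a).}
A link becomes current with load below $2t$ and is abandoned with load at least $4t$. At most $m+n$ token strikes and $(4t+1)p$ other strikes are ever placed. So current links change $O(n+m/t+p)$ times in all.

While the stage and the current link of an ordinary vertex stay fixed, it uses at most two mailboxes, and none of its entries is extracted by Lemma~\ref{lem:ordinary}-(a). So it creates at most two entries in that period. Exceptional vertices create $O(n)$ entries by Lemma~\ref{lem:partial}-(b).

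{\bf Proof of Part (b).}
Partial calls run $O(n)$ searches. An exceptional vertex is the root of at most $L$ searches in full calls, which adds $O(n)$. Let an ordinary vertex $x$ be the root of an exhausted search. The call is full and contains $x$, so $x$ has been released by Lemma~\ref{lem:ordinary}-(c). The search defers $x$, and $x$ must be offered before it is in another input. By Lemma~\ref{lem:ordinary}-(d), it is the root of at most $1+|W(x)|$ exhausted searches.

{\bf Proof of Part (c).}
Building the binary heaps and deleting listed edges takes $O(m)$ time. Moving an edge takes $O(\log g)=O(k)$ time, and the exceptional vertices have at most $n/g^5$ outgoing edges. Suppose an ordinary vertex $u$ is first expanded in $X$. Then $X$ is full and contains $u$, and every later expansion of $u$ occurs in the subtree of $X$. The head $v$ of a moved edge thus has $d(v)<B_X$. It has $d(v)\ge A_X$ because the edge entered the heap. By Lemma~\ref{lem:ordinary}-(c), we have $v\in W(u)$.
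\end{proof}

\subsection{The total running time}\label{sec:total}

We now add the costs and substitute the parameters.

\begin{theorem}[Formal version of Theorem~\ref{thm:informal}]\label{thm:formal}
For every directed graph with $n$ vertices, $m$ edges, and nonnegative real weights, the preprocessing of Section~\ref{sec:labels} followed by $\textnormal{\textsc{Search}}(L,\infty,\{s\})$ computes all distances from $s$. The output is correct for every choice of hubs. The expected running time in the comparison-addition model is $O(m+n\log^{6/7}n)$, with an absolute implied constant.
\end{theorem}
\begin{proof}
Correctness is Lemma~\ref{lem:contract}. Preprocessing takes linear time, so it suffices to analyze the preprocessed graph. Let $P$ be the total number of pulled items. Lemma~\ref{lem:pulled} gives
\begin{equation}\label{eq:pulled}
P=O(tp+m/t+W+nL/k+n).
\end{equation}
By Lemmas~\ref{lem:contract} and~\ref{lem:partial}-(a), we also have $\sum_X(|S_X|+U_X)=O(nL)$.

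\paragraph{Step 1: Overhead per call.}
A full call created by a pull that is not large is the last child of its parent. Such calls form chains of length at most $L$. Each chain hangs from the top call, a partial call, or a call created by a large pull. There are at most $n/g^9$ partial calls and at most $2P/M_1\le2P/g^{20}$ large pulls. So there are at most $g(1+n/g^9+2P/g^{20})$ calls, which is polynomial in $n$. An overhead of $O(g^3)$ per call sums to $O(n+P)$.

\paragraph{Step 2: Pulls.}
Consider a pull by a call $X$ of level $\ell$ that removes $r$ of $N$ items. By Lemmas~\ref{lem:partial}-(c) and~\ref{lem:contract}-(c), we have $N=O(g\Lambda_\ell)$. We apply Lemma~\ref{lem:queue}-(c), with the term $g^3$ covered by Step~1.
\begin{itemize}
\item If the pull is large, then $gN/r=O(g^{12}2^t)$, and the cost is $O(rt)$.
\item If the child is partial, the cost is $O(gM_\ell)$. These costs sum to $O(n)$ by Lemma~\ref{lem:partial}-(a).
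\item Otherwise this is the last pull of $X$. We have
\[
r\log(2+gN/r)=O(rt+gN/2^t)=O(rt+|S_X|+U_X).
\]
The first step follows from $\lg y\le t+y/2^t$. The second follows from Lemma~\ref{lem:partial}-(c) and $2^t\ge g^{20}$.
\end{itemize}
Finding the pulled items thus takes $O(tP+nL)$ time. Extracting group members takes $O(nL)$ time. A mailbox has at most $g$ entries, so extracting entries takes $O(k(nL+m/t+p))$ time by Lemma~\ref{lem:other}-(a).

\paragraph{Step 3: The remaining work.}
Relaxations, offers, and closings take $O(m+n)$ time by Lemmas~\ref{lem:queue}-(b) and~\ref{lem:partial}-(b). A level-zero heap has size $2^{O(t)}$, so its extractions take $O(nt)$ time in all. The forests have total size $O(nL)$. By Lemmas~\ref{lem:forest}-(b) and~\ref{lem:other}, grouping and list maintenance take $O(m+knL+t(n+W))$ time. This also pays for examining the deferred vertices when calls return.

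\paragraph{Step 4: Combine the charges.}
Substituting Eq.~\eqref{eq:pulled} and using $t=k^2$, the running time is
\[
O(m+t^2p+tW+knL+tn).
\]
We have $\E[t^2p]\le2mt^2/K=2m$. Lemma~\ref{lem:near} gives $\E[tW]=O(ntK+nL)=O(nk^6+nL)$. Finally, $kL\le g/k+k$ and $k=\Theta(g^{1/7})$. The expected time is therefore
\[
O(m+nk^6+ng/k)=O(m+n\log^{6/7}n).\qedhere
\]
\end{proof}

\section*{AI Disclosure}
This paper was written by an AI model. Its proofs have not been checked by a human reader or a proof assistant.

\end{document}
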